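\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{Theoremx}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calP}{\mathscr{P}}
\newcommand{\calQ}{\mathscr{Q}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Hom}{Hom}

\title{Affine lines on log Calabi--Yau threefolds}
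\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be any smooth anticanonical surface in a smooth complex Fano threefold $Y$. We prove that the images of
non-constant morphisms $\Aff^1\to Y\setminus D$ are Zariski dense. They are obtained by deforming rigid rational curves
out of the boundary. By degeneration, we also obtain density on the complement of a very general hypersurface of degree
$n+1$ in $\PP^n$ for all $n\geq3$.
\end{abstract}

\maketitle

\section{Introduction}

Every complex projective K3 surface contains infinitely many rational curves, by a theorem of Chen--Gounelas--Liedtke
\cite{CGL} which completed earlier work including \cite{BHT,LL}. For a pair $(Y,D)$, the role of rational curves is
played by \emph{$\Aff^1$-curves}, the rational curves whose normalisation meets $D$ at a single point. X.~Chen and Y.~Zhu
\cite{logK3} asked which log K3 surfaces contain infinitely many $\Aff^1$-curves, and answered this for genuine log K3
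surfaces of type II. We solve the corresponding problem for log Calabi--Yau threefolds with smooth ample boundary
(Theorem \ref{thm: main} is a more general version).

\begin{thmA}
Let $Y$ be a smooth complex Fano threefold and let $D\in|-K_Y|$ be smooth. Then the $\Aff^1$-curves of $(Y,D)$ are
Zariski dense in $Y$. The same holds for every smooth ample divisor $D$ on a smooth projective threefold $Y$ such that
$\kappa(Y,K_Y+D)\leq1$.
\end{thmA}

The pair is not assumed to be general. For example, if $F$ is any quartic form defining a smooth surface in $\PP^3$, then
the non-constant polynomial solutions of
\[
F(x_0(t),x_1(t),x_2(t),x_3(t))=1
\]
are Zariski dense in the affine threefold $F=1$. The solutions of degree one come from the classical flecnodal lines, and
those of any bounded degree lie on a surface. To our knowledge, density was not previously known in this case, even for
very general $F$. Logarithmic Gromov--Witten theory provides virtual counts of $\Aff^1$-curves (see for instance
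\cite{GGR}), but these include multiple covers and curves with components inside $D$. Specialisation from a general pair
has the same defect, as the curves may break or fall into $D$.

The proof takes the rational curves inside $D$ as its starting point. Q.~Chen and Y.~Zhu \cite{CZ14,CZ19} showed that
\emph{free} rational curves in the boundary, of positive normal degree, deform to $\Aff^1$-curves. A K3 surface has no
free rational curves. However, its rational curves exceed their expected dimension by only one, while the binary forms
with a single root form a cone of dimension two. Comparing these two numbers shows that \emph{every} rational curve in
$D$, however singular, is a limit of $\Aff^1$-curves. Since there are infinitely many such limits by \cite{CGL}, the
$\Aff^1$-curves cannot lie on a surface. Adjunction theory then gives the second assertion of Theorem A.

In higher dimension it is not known whether rational curves are always dense in the boundary, and we do not obtain a
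result for every pair. In the last part of the paper we instead degenerate to a family of Markoff cubic surfaces, which
gives the following.

\begin{thmB}
Let $n\geq3$ and let $D\subset\PP^n$ be defined by a form $F$ of degree $n+1$. Then the $\Aff^1$-curves of $(\PP^n,D)$ are
Zariski dense if $F$ is very general, or if $F$ has integer coefficients and is congruent modulo some prime to
\begin{equation}\label{eq: F0}
F_0=x_0\,\bigl(x_0(x_1^2+x_2^2+x_3^2)-x_1x_2x_3\bigr)\prod_{i=4}^n x_i .
\end{equation}
\end{thmB}

In particular, density holds for a Zariski dense set of smooth hypersurfaces defined over $\QQ$.

\begin{Notation}
Varieties are irreducible and, unless stated otherwise, defined over $\CC$. Let $D$ be an effective Cartier divisor on a
projective variety $Y$. An \emph{$\Aff^1$-curve} of $(Y,D)$ is the image of a morphism $g:\PP^1\to Y$ for which the set
$g^{-1}(D)$ is a single point. We write $Z(Y,D)\subset Y$ for the Zariski closure of the union of all $\Aff^1$-curves, so
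that density means $Z(Y,D)=Y$. A property holds for a \emph{very general} point if it holds outside a countable union of
proper closed subsets.
\end{Notation}

\section{Deforming rational curves out of the boundary}
\label{sec: deform}

In this section we give a criterion for a rational curve in the boundary to be a limit of $\Aff^1$-curves. It will be
applied to threefolds in Section \ref{sec: density}. Throughout, $Y$ is a projective variety of dimension $n$ and $D$ is
a prime divisor contained in the smooth locus of $Y$.

\begin{Definition}
A morphism $f:\PP^1\to D$ is \emph{admissible} if $\deg f^*\OO_Y(D)>0$ and
\begin{equation}\label{eq: admissible}
\dim_{[f]}\Hom(\PP^1,D)\leq n-\deg f^*(K_Y+D).
\end{equation}
\end{Definition}

By adjunction, the expected dimension of $\Hom(\PP^1,D)$ at $[f]$ is $n-1-\deg f^*(K_Y+D)$. Thus \eqref{eq: admissible}
allows an excess of one. We do not require that $f$ be an immersion, or that $\Hom(\PP^1,D)$ be reduced at $[f]$.
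Dimension estimates of the type used below go back to Mori and, for curves with tangency conditions, to Keel--McKernan
\cite{KeM}.

\begin{Proposition}\label{prop: deform}
Let $f:\PP^1\to D$ be admissible and let $e=\deg f^*\OO_Y(D)$. Then there is an irreducible locally closed subset
$T\subset\Hom(\PP^1,Y)$ containing $[f]$ whose general member $g$ satisfies $g(\PP^1)\not\subset D$ and $g^*D=e\,p$ for
some point $p\in\PP^1$. In particular, $f(\PP^1)\subset Z(Y,D)$.
\end{Proposition}

\begin{proof}
Let $H$ be a connected affine open neighbourhood of $[f]$ in $\Hom(\PP^1,Y)$ and let $u:\PP^1\times H\to Y$ be the
universal morphism. As $Y$ is smooth along the image of $f$, Mori's estimate \cite[Theorem II.1.2]{Kollar} gives
\begin{equation}\label{eq: mori}
\dim_{[f]}H\geq n-\deg f^*K_Y .
\end{equation}
The line bundle $u^*\OO_Y(D)$ has degree $e$ on every fibre over $H$. After shrinking $H$, we may therefore identify it
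with the pullback of $\OO_{\PP^1}(e)$. Pulling back an equation of $D$ then defines a morphism
\[
\sigma:H\longrightarrow V:=\HH^0(\PP^1,\OO_{\PP^1}(e))\cong\Aff^{e+1}.
\]
We have $\sigma(g)=0$ if and only if $g(\PP^1)\subset D$. Otherwise $g^*D$ is the divisor of the binary form $\sigma(g)$.

Let $C\subset V$ be the set of $e$-th powers of linear forms. Since $e\geq1$, it is the affine cone over a rational normal
curve, so it is closed, irreducible of dimension two, and contains $0=\sigma(f)$. The closed set $\sigma^{-1}(C)$ is
isomorphic to the subset of $H\times C$ defined by the $e+1$ equations $\sigma(g)=v$. By Krull's theorem and
\eqref{eq: mori},
\[
\dim_{[f]}\sigma^{-1}(C)\geq\dim_{[f]}H+2-(e+1)\geq n+1-\deg f^*(K_Y+D).
\]
By \eqref{eq: admissible}, this is strictly larger than $\dim_{[f]}\sigma^{-1}(0)$. Hence some irreducible component $T$
of $\sigma^{-1}(C)$ passes through $[f]$ and is not contained in $\sigma^{-1}(0)$. For $g$ in the dense open subset
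$T^\circ=T\setminus\sigma^{-1}(0)$, the form $\sigma(g)$ is the $e$-th power of a non-zero linear form, as required.

Finally, the closed set $Z(Y,D)$ contains $u(\PP^1\times T^\circ)$, so it contains $u(\PP^1\times T)\supset f(\PP^1)$.
\end{proof}

\begin{Corollary}\label{cor: criterion}
If the images of admissible morphisms are Zariski dense in $D$, then $Z(Y,D)=Y$.
\end{Corollary}

\begin{proof}
By Proposition \ref{prop: deform}, $D$ is contained in $Z(Y,D)$, hence in one of its irreducible components $Z'$. Every
$\Aff^1$-curve is the closure of its intersection with $Y\setminus D$. So $Z(Y,D)$ is the closure of a subset of
$Y\setminus D$, and none of its components lies in $D$. Thus $Z'$ strictly contains the divisor $D$, and $Z'=Y$.
\end{proof}

We will also need the case of a uniruled boundary, which is due to Q.~Chen and Y.~Zhu \cite{CZ14}.

\begin{Corollary}\label{cor: uniruled}
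If $Y$ and $D$ are smooth and $D$ is ample and uniruled, then $Z(Y,D)=Y$.
\end{Corollary}

\begin{proof}
The images of non-constant free morphisms $f:\PP^1\to D$ are dense in $D$. At such a morphism, $\Hom(\PP^1,D)$ is smooth
of dimension $n-1-\deg f^*K_D$, so $f$ is admissible.
\end{proof}

\section{Density of affine lines}
\label{sec: density}

We now apply Corollary \ref{cor: criterion} to threefolds. The following statement contains Theorem A.

\begin{Theorem}\label{thm: main}
Let $Y$ be a projective threefold and let $D$ be a prime divisor contained in its smooth locus. Then $Z(Y,D)=Y$ in each of
the following cases:
\begin{enumerate}
\item[(a)] $D$ has at worst rational double points, its minimal resolution is a K3 or an Enriques surface, and
$h^0(D,\OO_D(mD))\geq2$ for some $m>0$;
\item[(b)] $Y$ and $D$ are smooth, $D$ is ample, and $\kappa(Y,K_Y+D)\leq1$.
\end{enumerate}
\end{Theorem}

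\begin{Remark}
Case (a) covers every anticanonical K3 surface with rational double points in a smooth threefold with $-K_Y$ big and nef.
In case (b), $\kappa(Y,K_Y+D)$ is the logarithmic Kodaira dimension of $Y\setminus D$. When it equals three, the
Lang--Vojta conjecture predicts that $Z(Y,D)\neq Y$. We make no claim when it equals two.
\end{Remark}

\subsection{The proof of Theorem \ref{thm: main}}

The argument has three parts.
\begin{enumerate}
\item In case (a), all but finitely many rational curves in $D$ give admissible morphisms, so Corollary
\ref{cor: criterion} applies.
\item A del Pezzo surface with a smooth anticanonical curve has infinitely many $\Aff^1$-curves.
\item Adjunction theory reduces case (b) to these two statements and Corollary \ref{cor: uniruled}.
\end{enumerate}

For the first part we use the following result \cite[Theorem A]{CGL}.

\begin{Theoremx}[Chen--Gounelas--Liedtke]
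Every projective K3 surface over $\CC$ contains infinitely many integral curves of geometric genus zero.
\end{Theoremx}

Taking images from the K3 cover, the same follows for Enriques surfaces.

\begin{proof}[Proof of Theorem \ref{thm: main} in case (a)]
Let $\nu:S\to D$ be the minimal resolution and let $N=\nu^*\OO_D(D)$. Write $mN\sim M+B$, where $M\neq0$ is the moving
part of $|mN|$ and $B$ is its fixed part. Then $M$ is nef.

We claim that only finitely many rational curves $R\subset S$ satisfy $M\cdot R=0$. If $M^2>0$, this follows from the
Hodge Index Theorem. If $M^2=0$, then $|M|$ has no base points and defines a fibration over a curve, whose general fibre
is smooth of genus one by adjunction. The rational curves with $M\cdot R=0$ are then components of the finitely many
singular fibres. This proves the claim.

Hence there are infinitely many rational curves $R\subset S$ which satisfy $M\cdot R>0$, are not components of $B$, and
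are not contracted by $\nu$. Fix one of them and let $f:\PP^1\to D$ be the normalisation of $\nu(R)$. Then
\[
\deg f^*\OO_Y(D)=N\cdot R>0
\qquad\text{and}\qquad
\deg f^*(K_Y+D)=K_S\cdot R=0,
\]
where the second formula uses adjunction and the fact that $\nu$ is crepant.

Let $T$ be an irreducible component of $\Hom(\PP^1,D)$ through $[f]$. As $D$ is not uniruled, the image of $\PP^1\times T$
is not dense in $D$. It is irreducible and contains $\nu(R)$, so it equals $\nu(R)$. The degree against an ample divisor is
constant on $T$, so every member of $T$ is the composition of $f$ with an automorphism of $\PP^1$. Therefore $\dim T\leq3$,
which is \eqref{eq: admissible} for $n=3$.

Thus $D$ contains infinitely many distinct curves which are images of admissible morphisms. They are Zariski dense in the
surface $D$, and Corollary \ref{cor: criterion} gives $Z(Y,D)=Y$.
\end{proof}

The second part is well known in various forms, see for instance \cite{Takahashi} for the plane. We need it for every
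pair, so we include a proof. The passage from a plane cubic to a cubic surface is a standard device in the study of
integral points, cf.\ \cite{Beukers}.

\begin{Lemma}\label{lem: del Pezzo}
Let $S$ be a smooth del Pezzo surface and let $E\in|-K_S|$ be smooth. Then $(S,E)$ has infinitely many $\Aff^1$-curves.
\end{Lemma}

\begin{proof}
Suppose first that $S\not\cong\PP^2$. Then there is a morphism $S\to\PP^1$ with general fibre $\Phi\cong\PP^1$, and it has
a section $\Sigma$. As $\Sigma^2\geq-1$, the divisor $L=\Sigma+k\Phi$ is big and nef for all $k\geq1$. By
Kawamata--Viehweg vanishing, $\HH^1(S,L-E)=\HH^1(S,K_S+L)=0$, so the restriction
\[
\HH^0(S,L)\longrightarrow\HH^0(E,L|_E)
\]
is surjective. Let $d=L\cdot E=\Sigma\cdot E+2k$. On the genus one curve $E$ there are $d^2$ points $p$ with
$L|_E\cong\OO_E(dp)$. For each of them there is thus a divisor $C_p\in|L|$ not containing $E$ such that $C_p|_E=dp$.

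Since $C_p\cdot\Phi=1$, one component of $C_p$ is a section of $S\to\PP^1$, hence a smooth rational curve. It meets the
ample curve $E$, and can do so only at $p$. We obtain $d^2$ distinct $\Aff^1$-curves, and $d$ tends to infinity with $k$.

If $S=\PP^2$ and $E$ has equation $G=0$, let $S'\subset\PP^3$ be the smooth cubic surface $w^3=G$ and let $E'$ be its plane
section $w=0$. The projection $S'\to\PP^2$ is finite and the preimage of $E$ is supported on $E'$. So the infinitely many
$\Aff^1$-curves of $(S',E')$ map to infinitely many $\Aff^1$-curves of $(\PP^2,E)$.
\end{proof}

The third part is the classical first reduction of adjunction theory \cite[Chapter 7]{BS}. We derive what we need from
Mori's classification of extremal contractions.

\begin{proof}[Proof of Theorem \ref{thm: main} in case (b)]
We argue by induction on the Picard number of $Y$.

Suppose first that $K_Y+D$ is nef. By the Base Point Free Theorem \cite[Theorem 3.3]{KM}, it is semiample and defines a
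morphism with connected fibres onto a normal variety of dimension $\kappa(Y,K_Y+D)\leq1$.

If this variety is a point, then $-K_Y\equiv D$ is ample. On a Fano manifold numerical and linear equivalence agree, so
$D\in|-K_Y|$. Then $K_D\sim0$, and $\HH^1(D,\OO_D)=0$ by Kodaira vanishing. So $D$ is a K3 surface and case (a) applies.
If the variety is a curve, let $\Phi$ be a general fibre. Both $\Phi$ and $D\cap\Phi$ are smooth, and
$-K_\Phi\equiv D|_\Phi$ is ample. So $\Phi$ is a del Pezzo surface and $D\cap\Phi$ is anticanonical. By Lemma
\ref{lem: del Pezzo}, $Z(Y,D)$ contains the general fibre and is therefore all of $Y$.

Suppose now that $K_Y+D$ is not nef. As $D$ is ample, the Cone Theorem \cite[Theorem 1.24]{KM} gives a $K_Y$-negative
extremal ray on which $K_Y+D$ is negative. Let $\varphi:Y\to Y'$ be its contraction. Every curve $C$ contracted by
$\varphi$ satisfies
\begin{equation}\label{eq: length}
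-K_Y\cdot C>D\cdot C\geq1 .
\end{equation}

Assume that $\dim Y'<3$ and let $\Phi$ be a general fibre. Then $\Phi$ and $D\cap\Phi$ are smooth and
$-(K_\Phi+D|_\Phi)$ is ample. If $\dim\Phi=1$, then $\Phi\cong\PP^1$ and $D\cdot\Phi=1$, so the general fibre is itself an
$\Aff^1$-curve. If $\dim\Phi\geq2$, then $D\cap\Phi$ is a Fano manifold of positive dimension by adjunction. Hence $D$ is
uniruled and Corollary \ref{cor: uniruled} applies.

It remains to treat the case where $\varphi$ is birational. By \cite[Theorem 3.3]{Mori}, either $\varphi$ contracts a
curve $C$ with $-K_Y\cdot C=1$, or $Y'$ is smooth and $\varphi$ is the blowup of a point $y$. The first alternative
contradicts \eqref{eq: length}. In the second, let $P\cong\PP^2$ be the exceptional divisor. A line $C\subset P$ has
$-K_Y\cdot C=2$, so $D\cdot C=1$ by \eqref{eq: length}. Setting $D'=\varphi(D)$, we get
\[
\varphi^*D'=D+P
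\qquad\text{and}\qquad
K_Y+D=\varphi^*(K_{Y'}+D')+P .
\]
Thus $D'$ has multiplicity one at $y$ and is smooth, and $\kappa(Y',K_{Y'}+D')=\kappa(Y,K_Y+D)$.

Let us check that $D'$ is ample. Let $W'\subset Y'$ be a subvariety of dimension $r\geq1$ with strict transform $W$. Since
$\varphi^*D'$ is trivial on $P$ and $W\not\subset P$,
\[
(D')^r\cdot W'=\varphi^*D'\cdot(D+P)^{r-1}\cdot W=(D+P)\cdot D^{r-1}\cdot W\geq D^r\cdot W>0 ,
\]
and the Nakai--Moishezon criterion applies.

By induction, $Z(Y',D')=Y'$. If $g':\PP^1\to Y'$ satisfies $(g')^{-1}(D')=\{p\}$, then its lift $g:\PP^1\to Y$ satisfies
$g^{-1}(D)\subset\{p\}$, with equality because $D$ is ample. So the strict transforms of $\Aff^1$-curves of $(Y',D')$ are
$\Aff^1$-curves of $(Y,D)$, and $Z(Y,D)=Y$.
\end{proof}

In the log Calabi--Yau case, no bounded family of curves accounts for this density.

\begin{Corollary}\label{cor: unbounded}
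Let $Y$ be a smooth Fano threefold and let $D\in|-K_Y|$ be smooth. For every integer $e_0$, the $\Aff^1$-curves $C$ with
$D\cdot C>e_0$ are Zariski dense in $Y$. If $Y=\PP^3$ and $D$ has equation $F=0$, then the images of the polynomial
solutions of $F(x(t))=1$ of degree greater than any given bound are Zariski dense in $\{F=1\}\subset\Aff^4$.
\end{Corollary}

\begin{proof}
By Theorem \ref{thm: main}, for the first assertion it suffices to show that the $\Aff^1$-curves with $D\cdot C\leq e_0$
are not dense. They form a bounded family. If they were dense, there would be a smooth affine surface $T$ and a dominant
morphism $u:\PP^1\times T\to Y$ with $u^{-1}(D)=\{\infty\}\times T$ as sets. Let $\Omega$ be a non-zero $3$-form on $Y$
with a simple pole along $D$ and no other poles. Then $u^*\Omega$ is non-zero, and its only possible pole is a simple one
along $\{\infty\}\times T$. On a general fibre over $T$, it gives a non-zero section of
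$\omega_{\PP^1}(\infty)\cong\OO_{\PP^1}(-1)$, a contradiction.

For the second assertion, the irreducible variety $\{F=1\}$ is a finite \'etale cover of $\PP^3\setminus D$, and every
morphism from $\Aff^1$ lifts to this cover.
\end{proof}

\subsection{Higher dimensions}

Corollary \ref{cor: criterion} holds in every dimension, but it requires a dense set of rational curves in $D$. To prove
Theorem B without this input, we write down polynomial solutions of $F_0=1$, with $F_0$ as in \eqref{eq: F0}, and show that
they move in the expected dimension. They then deform to solutions of $F=1$. Lifting curves from positive characteristic
by such a dimension count is the method used for K3 surfaces in \cite{BHT,LL}.

Let $k$ be an algebraically closed field of any characteristic and let
\[
M(a,b,c)=a^2+b^2+c^2-abc .
\]
This polynomial is symmetric and is invariant under Markoff's substitution $c\mapsto ab-c$ \cite{Markoff}. For $\mu\in k$,
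define $u_j\in k[t]$ by
\[
u_0=2,\qquad u_1=t+\mu,\qquad u_{j+1}=tu_j-u_{j-1}.
\]
Then $\deg u_j=j$ for $j\geq1$, and invariance gives
\begin{equation}\label{eq: markoff}
M(t,u_j,u_{j+1})=M(t,u_0,u_1)=4+\mu^2 .
\end{equation}

\begin{Lemma}\label{lem: markoff}
For $j\geq1$, let $\Sigma_j$ be the set of triples $(a,b,c)$ of polynomials in $k[t]$ of degree at most $j+1$ such that
$M(a,b,c)$ is constant and
\[
\deg a\geq1,\qquad \deg b\geq j,\qquad \deg c=j+1 .
\]
Then $\dim\Sigma_j\leq3$.
\end{Lemma}

\begin{proof}
Let $(a,b,c)\in\Sigma_j$ and $\lambda=M(a,b,c)$. The polynomial $abc=a^2+b^2+c^2-\lambda$ has degree at most $2j+2$, which
forces $\deg a=1$ and $\deg b=j$. Put $b'=ab-c$. Then
\[
M(a,b',b)=\lambda
\qquad\text{and}\qquad
b'c=a^2+b^2-\lambda .
\]
If $j\geq2$, it follows that $\deg b'=j-1$, so $(a,b,c)\mapsto(a,b',b)$ is an injective morphism
$\Sigma_j\to\Sigma_{j-1}$. We may therefore assume that $j=1$.

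In this case $\deg(b'c)\leq2=\deg c$, so $b'$ is constant. Write $b=\alpha a+\beta$ with $\alpha\in k^*$ and $\beta\in k$.
Then
\[
M(a,b',b)=(1+\alpha^2-\alpha b')\,a^2+\beta(2\alpha-b')\,a+\beta^2+(b')^2 ,
\]
which is constant only if $b'=\alpha+\alpha^{-1}$ and $\beta(\alpha^2-1)=0$. So $(a,b,c)$ is determined by the two
coefficients of $a$ and a point $(\alpha,\beta)$ on a curve.
\end{proof}

For a form $F$ of degree $n+1$ in $x_0,\ldots,x_n$ with coefficients in a ring $A$, let $\calP_d(F)$ be the affine
$A$-scheme of tuples $x(t)=(x_0(t),\ldots,x_n(t))$ of polynomials of degree at most $d$ with $F(x(t))=1$. It is defined by
$(n+1)d+1$ equations in $(n+1)(d+1)$ variables, so its expected relative dimension is $n$. Note that
\[
F_0=x_0^4\;M\Bigl(\frac{x_1}{x_0},\frac{x_2}{x_0},\frac{x_3}{x_0}\Bigr)\prod_{i=4}^n x_i .
\]
By \eqref{eq: markoff}, for $j\geq1$ and $\mu,c_0,c_4,\ldots,c_n\in k$ with $c_0^4(4+\mu^2)\prod_{i\geq4}c_i=1$, we obtain a
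$k$-point
\begin{equation}\label{eq: xi}
\xi=(c_0,\ c_0t,\ c_0u_j,\ c_0u_{j+1},\ c_4,\ldots,c_n)\in\calP_{j+1}(F_0).
\end{equation}

\begin{Lemma}\label{lem: special fibre}
Over $k$, the scheme $\calP_{j+1}(F_0)$ has dimension at most $n$ at every point \eqref{eq: xi}. Moreover, the points
$[\xi(\tau)]$, for all $\xi$ as in \eqref{eq: xi} and all $\tau\in k$, are Zariski dense in $\PP^n_k$.
\end{Lemma}

\begin{proof}
If $F_0(x(t))=1$, then each factor in \eqref{eq: F0} is a non-zero constant. Consider the open neighbourhood of $\xi$ where
the coefficients of $t$ in $x_1$, of $t^j$ in $x_2$ and of $t^{j+1}$ in $x_3$ are non-zero. There, the triple
$(x_1,x_2,x_3)/x_0$ lies in $\Sigma_j$. This triple and the $n-3$ constants $x_4,\ldots,x_n$ determine $x_0^4$, and hence
determine $x(t)$ up to finitely many choices. The first assertion now follows from Lemma \ref{lem: markoff}.

For the second, fix $\mu$ with $\lambda=4+\mu^2\neq0$. The surface $M=\lambda$ in $\Aff^3_k$ is irreducible. Otherwise
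$M-\lambda$ would have a linear factor whose leading form divides $abc$, so by symmetry a factor $c-\gamma$ with
$\gamma\in k$, whereas $M(a,b,\gamma)$ is not constant. The curves $\tau\mapsto(\tau,u_j(\tau),u_{j+1}(\tau))$ for $j\geq1$
are pairwise distinct and lie on this surface, so they are dense in it. Varying $\mu$, we get a dense subset of $\Aff^3_k$.
Finally, the ratios $c_i/c_0\in k^*$ for $i\geq4$ can be prescribed arbitrarily, independently of $\mu$ and $j$.
\end{proof}

\begin{Theorem}\label{thm: higher}
Let $n\geq3$, let $A\subset\CC$ be a Noetherian local subring, and let $F\in A[x_0,\ldots,x_n]$ be a form of degree $n+1$
which reduces to $F_0$ modulo the maximal ideal. If $D\subset\PP^n_\CC$ is the hypersurface $F=0$, then
$Z(\PP^n,D)=\PP^n$.
\end{Theorem}

\begin{proof}
Fix $m\geq1$. We show that no hypersurface of degree $m$ contains $Z(\PP^n,D)$. Let $k$ be an algebraic closure of the
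residue field of $A$ and let $w_1,\ldots,w_r$ be the monomials of degree $m$ in $x_0,\ldots,x_n$. By Lemma
\ref{lem: special fibre}, there are $k$-points $\xi_i\in\calP_{d_i}(F_0)$ of the form \eqref{eq: xi} and elements
$\tau_i\in k$, for $i=1,\ldots,r$, such that
\[
\det\bigl(w_l(\xi_i(\tau_i))\bigr)_{1\leq i,l\leq r}\neq0 .
\]
These data define a point $q$ in the closed fibre of the fibre product
\[
\calQ=\prod_{i=1}^r\bigl(\calP_{d_i}(F)\times\Aff^1\bigr)
\]
over $A$. Let $\delta$ be the regular function on $\calQ$ given by the above determinant, multiplied by the coefficients of
$t^{d_i}$ in the entry $x_3$ of the $i$-th tuple for all $i$. It does not vanish at $q$.

The scheme $\calQ$ is defined in an affine space over $A$, and the number of variables exceeds the number of equations by
$r(n+1)$. By Lemma \ref{lem: special fibre}, its closed fibre has dimension at most $r(n+1)$ at $q$. So the equations form
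a regular sequence at $q$ on the closed fibre of the affine space, and $\calQ$ is flat over $A$ at $q$ by
\cite[Corollary to Theorem 22.5]{Matsumura}. By going-down, $q$ is a specialisation of a point of the generic fibre, and
$\delta$ does not vanish at that point. Hence the open subset $\delta\neq0$ of $\calQ\otimes_A\CC$ is non-empty.

A complex point of this open subset consists of non-constant solutions $x^{(i)}(t)$ of $F=1$ and numbers $\tau_i'\in\CC$
such that the $r$ points $[x^{(i)}(\tau_i')]$ lie on no hypersurface of degree $m$. As $\{F=1\}\to\PP^n\setminus D$ is
finite, each $x^{(i)}$ defines a non-constant morphism $\Aff^1\to\PP^n\setminus D$. Its extension to $\PP^1$ meets $D$
exactly at infinity, so these $r$ points lie in $Z(\PP^n,D)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $F$ has integer coefficients and $F\equiv F_0$ modulo a prime $p$, apply Theorem \ref{thm: higher} with
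$A=\ZZ_{(p)}$. If $F$ is very general, its coefficients are algebraically independent over $\QQ$, so they generate a
polynomial ring over $\QQ$ inside $\CC$. Let $A$ be the localisation of this ring at the kernel of the homomorphism to
$\QQ$ which sends each coefficient of $F$ to the corresponding coefficient of $F_0$. Then $F$ reduces to $F_0$, and Theorem
\ref{thm: higher} applies again.
\end{proof}

\end{document}
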